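\documentclass[12pt, oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\id}{id}

\title[Sharp loss of derivatives in the cohomological equation]{Sharp loss of derivatives in the cohomological equation for partially hyperbolic diffeomorphisms}
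\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an accessible partially hyperbolic diffeomorphism whose hyperbolic rates dominate the $b$-th power of its center rates, with $b \geq 1$. We prove that if $\varphi$ is $C^r$ with $r \leq b+1$, then the continuous solutions of $u \circ f - u = \varphi$ are $C^{rb/(b+1)}$, and that this exponent is optimal for all such $b$ and $r$. Center bunching is not required. In particular, the loss of one derivative in Wilkinson's regularity theorem cannot be reduced, which answers her question in the negative. A loss also occurs for conservative diffeomorphisms of $\T^3$. As an application, we disprove her conjecture that the accessibility classes of an $r$-bunched $C^r$ diffeomorphism are $C^r$ submanifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold. A diffeomorphism $f : M \to M$ is \emph{partially hyperbolic} if there are an invariant splitting $TM = E^s \oplus E^c \oplus E^u$, a Riemannian metric, and positive continuous functions $\nu,\hat\nu,\gamma,\hat\gamma$ with $\nu, \hat\nu < 1$, such that
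\[
|Df\, v^s| < \nu < \gamma < |Df\, v^c| < \hat\gamma^{-1} < \hat\nu^{-1} < |Df\, v^u|
\]
for all unit vectors $v^s,v^c,v^u$ in the three bundles over the same point. The bundles $E^s$ and $E^u$ are tangent to foliations $W^s$ and $W^u$. An \emph{$su$-path} is a concatenation of finitely many arcs, called legs, each contained in a leaf of one of these foliations. The points that can be joined to $x$ by an $su$-path form the \emph{accessibility class} of $x$, and $f$ is \emph{accessible} if there is only one class.

This paper concerns the \emph{cohomological equation}
\begin{equation}
\label{equation:cohomological}
u \circ f - u = \varphi, \qquad \varphi : M \to \R.
\end{equation}
When $f$ is accessible, a continuous solution is unique up to a constant, and one would like to know how much of the regularity of $\varphi$ it inherits. For Anosov diffeomorphisms nothing is lost: if $f$ and $\varphi$ are $C^r$ and $r>1$ is not an integer, then $u$ is $C^r$ \cite{Livsic,LMM,Journe}. In the partially hyperbolic case, the answer involves the following pointwise inequalities, where $b \geq 1$ is a real parameter:
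\begin{gather}
\label{equation:dominated}
\max(\nu,\hat\nu) < \min(\gamma,\hat\gamma)^b, \\
\label{equation:bunched}
\nu < \gamma\hat\gamma^b, \qquad \hat\nu < \hat\gamma\gamma^b.
\end{gather}
We say that $f$ is \emph{$b$-dominated} if the metric and the four functions can be chosen so that \eqref{equation:dominated} holds. In the terminology of \cite{Wilkinson}, $f$ is \emph{strongly $b$-bunched} if \eqref{equation:dominated} and \eqref{equation:bunched} both hold. It is \emph{$b$-bunched} if \eqref{equation:bunched} holds together with $\nu < \gamma^b$ and $\hat\nu<\hat\gamma^b$, and \emph{center bunched} if it is $1$-bunched.

Wilkinson \cite[Theorem A, parts II and IV]{Wilkinson} proved two regularity results for a continuous solution $u$ over an accessible $f$:
\begin{itemize}
\item if $f$ is $C^1$ and $\varphi$ is H\"older continuous, then $u$ is H\"older continuous;
\item if $f$ and $\varphi$ are $C^k$ for an integer $k \geq 2$, and $f$ is strongly $b$-bunched with $b < k-1$ or $b=1$, then $u$ is $C^b$.
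\end{itemize}
In \cite[\S 12]{Wilkinson}, she asked whether the H\"older exponent in the first statement can be improved, and whether the loss of one derivative in the second is necessary. The precise question is the following: if $f$ and $\varphi$ are $C^r$ with $r \geq 1$, and $f$ is accessible and $r$-bunched, is $u$ of class $C^r$, or at least of class $C^{r-\eps}$ for every $\eps > 0$? We show that the answer is no, and we determine the exact loss.

\subsection{Optimal regularity}

Our main results are the next two theorems.

\begin{theorem}
\label{theorem:regularity}
Let $b \geq 1$ and $0 < r \leq b+1$. Let $f$ be an accessible, $b$-dominated partially hyperbolic diffeomorphism of class $C^{\max(r,2)}$, and let $\varphi \in C^r(M)$. Then every continuous solution of \eqref{equation:cohomological} is of class $C^{rb/(b+1)}$.
\end{theorem}

\begin{theorem}
\label{theorem:sharp}
Let $b \geq 1$ and $q > b/(b+1)$. There exists an accessible, strongly $b$-bunched $C^\infty$ diffeomorphism $f$ of $\T^4$ with the following property. For every $r > 0$, there is $\varphi \in C^r(\T^4)$ such that \eqref{equation:cohomological} has a continuous solution which is not of class $C^{qr}$.
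\end{theorem}

Thus the exponent in Theorem \ref{theorem:regularity} is optimal for every pair $(b,r)$ in the stated range, even among smooth strongly $b$-bunched diffeomorphisms. To conclude that $u \in C^b$, it suffices that $\varphi \in C^{b+1}$, and no smaller exponent will do. For $r \leq 1$, the two theorems give the best H\"older exponent under $b$-domination.

Theorem \ref{theorem:regularity} does not use \eqref{equation:bunched}, and in particular does not require center bunching. It has the following consequences, the first of which is a case where the weak form of Wilkinson's question has a positive answer.

\begin{corollary}
\label{corollary:cases}
Let $r>0$, let $f$ be an accessible partially hyperbolic diffeomorphism of class $C^{\max(r,2)}$, and let $u$ be a continuous solution of \eqref{equation:cohomological} with $\varphi \in C^r(M)$.
\begin{enumerate}
\item If $\sup_M \|Df^{n}|_{E^c}\|$ grows subexponentially as $n \to \pm\infty$, for instance if $Df|_{E^c}$ is isometric, then $u \in C^{r-\eps}(M)$ for all $\eps \in (0,r)$.
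\item If $Df$ preserves a continuous symplectic form on $E^c$ and $r \leq 2$, then $u \in C^{r/2}(M)$.
\end{enumerate}
\end{corollary}

For $r > b+1$, our theorems only place the optimal exponent between $b$ and $rb/(b+1)$. We do not determine it in that range.

\subsection{Conservative examples}

The diffeomorphisms constructed for Theorem \ref{theorem:sharp} are not transitive. Preservation of volume, however, does not prevent a loss. Throughout the paper, $A$ is the automorphism $\left(\begin{smallmatrix} 2&1\\1&1\end{smallmatrix}\right)$ of $\T^2$.

\begin{theorem}
\label{theorem:conservative}
Every $C^\infty$ neighborhood of $A \times \id : \T^3 \to \T^3$ contains an accessible volume-preserving diffeomorphism $f$ for which there is $q \in (0,1)$ with the following property. For every $r > 0$, there is $\varphi \in C^r(\T^3)$ such that \eqref{equation:cohomological} has a continuous solution which is not of class $C^{qr}$.
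\end{theorem}

Given $b$, every diffeomorphism close enough to $A \times \id$ is strongly $b$-bunched. Note also that the number of derivatives lost over this fixed $f$ is unbounded as $r \to \infty$. We do not know whether the full loss of Theorem \ref{theorem:sharp} can occur for a volume-preserving map.

\subsection{Application to accessibility classes}

Wilkinson conjectured that the accessibility classes of an $r$-bunched partially hyperbolic $C^r$ diffeomorphism are injectively immersed $C^r$ submanifolds \cite[Conjecture 1.3]{Wilkinson}. This fails for every $r \geq 1$, even if almost one more derivative is allowed.

\begin{corollary}
\label{corollary:classes}
Let $1 \leq r \leq k < r+1$ be real numbers. There is an $r$-bunched partially hyperbolic $C^k$ diffeomorphism of $\T^5$ with a compact accessibility class which is not an injectively immersed $C^r$ submanifold. For $k=r$, there is a volume-preserving example on $\T^4$.
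\end{corollary}

\subsection{Blow-ups and their transport along leaves}

Theorem \ref{theorem:regularity} is proved by contradiction. If the exact regularity of $u$ is below $rb/(b+1)$, we magnify $u$ along a sequence of scales at which it is least regular. In the limit we obtain a family of functions on Euclidean space, not all of which are polynomials. The central estimate, Proposition \ref{proposition:estimate}, shows that these blow-ups are constant along stable and unstable leaves, up to polynomials and linear changes of variables. It holds because the contraction along the leaves beats the distortion of the center directions, and this comparison produces the threshold $rb/(b+1)$. By accessibility, a blow-up is then linearly equivalent to each of its own translates, and an averaging argument shows that it is a polynomial.

The examples come from an orbit along which one center direction is expanded under both forward and backward iteration. A bump function which is very thin in that direction becomes wider when it is pushed in either direction of time. Its sum along a long orbit segment is therefore much rougher than the coboundary of that sum, which only involves the two end terms.

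\subsection{Comparison with other work}

The study of \eqref{equation:cohomological} through $su$-paths is due to Katok and Kononenko \cite{KK}, who obtained smooth solutions for locally accessible systems with smooth strong bundles. Losses of regularity were found by Veech \cite{Veech} for toral automorphisms and by Dolgopyat \cite{Dolgopyat} for compact group extensions. Those examples are not accessible and the loss there is caused by small divisors; see also \cite{LiShi} for the jointly integrable case. Accessibility classes were shown to be $C^1$ by Rodriguez Hertz and V\'asquez \cite{RHV} for center bunched, dynamically coherent $C^2$ diffeomorphisms with two-dimensional center.

The principle that accessibility makes a solution homogeneous, and that homogeneity implies regularity, is the one used by Wilkinson, building on \cite{RSS}. We apply it to blow-ups of $u$ rather than to its graph, and so we need neither fake foliations nor Journ\'e's lemma. Proving regularity by a blow-up and a Liouville theorem is a standard method for elliptic equations \cite{Simon}, and our choice of scales is the device of P\'olya peaks \cite{Edrei}. In the examples, the summation along an orbit segment is in the spirit of Mather \cite{Mather}, and accessibility is checked with Brin's quadrilateral argument \cite{Brin}.

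\subsection{Organization of the paper}
\begin{itemize}
\item In \S\ref{section:blowups}, we construct the blow-ups and establish their basic properties.
\item In \S\ref{section:preliminaries}, we collect the facts needed about center curves, stable leaves and $su$-paths.
\item Theorem \ref{theorem:regularity} and Corollary \ref{corollary:cases} are proved in \S\ref{section:regularity}.
\item Theorems \ref{theorem:sharp} and \ref{theorem:conservative} and Corollary \ref{corollary:classes} are proved in \S\ref{section:examples}, which can be read independently.
\end{itemize}

\subsection{Conventions for H\"older spaces}

If $a>0$ is not an integer, $C^a$ stands for $C^{\lfloor a\rfloor, a - \lfloor a \rfloor}$. We write $[\,\cdot\,]_\kappa$ for the H\"older seminorm of exponent $\kappa \in (0,1)$. We will use the elementary inequality
\begin{equation}
\label{equation:translation}
\|g(\cdot + w) - g\|_{C^a} \leq C|w|^{a'}\|g\|_{C^{a+a'}}, \qquad a \notin \Z, \quad 0 < a' \leq 1.
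\end{equation}
Let $g = \sum_{j \geq 0} g_j$ be the Littlewood--Paley decomposition of a bounded function on $\R^d$. For $j \geq 1$, one has $g_j(x) = \int g(x+2^{-j}z)\psi(z)\, \dd z$, where $\psi$ is a Schwartz function all of whose moments vanish. For non-integer $a>0$, the $C^a$ norm of $g$ is equivalent to $\sup_j 2^{ja}\|g_j\|_\infty$, and $\|\sum_{j \in S} g_j\|_{C^a} \leq C\sup_{j \in S}2^{ja}\|g_j\|_\infty$ for every set of indices $S$.

\section{Blow-ups at the critical exponent}
\label{section:blowups}

We set up the argument by contradiction in \S\ref{ssection:setting}, choose the scales in \S\ref{ssection:scales}, and study the limits in \S\ref{ssection:properties}.

\subsection{Setting}
\label{ssection:setting}

Let $f,\varphi,u$ be as in Theorem \ref{theorem:regularity}, and put
\[
\alpha := \sup\{a > 0 ~:~ u \in C^a(M)\}.
\]
The first of Wilkinson's results quoted above gives $\alpha > 0$. Since \eqref{equation:dominated} is a strict inequality between continuous functions, it remains true when $b$ is slightly increased, and this strictly increases $rb/(b+1)$. It is therefore enough to prove that $\alpha \geq rb/(b+1)$ whenever $b > 1$ and $r \leq b+1$. Until the end of \S\ref{ssection:conclusion}, \emph{we assume that $b>1$ and $\alpha < rb/(b+1)$}.

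\subsubsection{Exponents}

Observe that $rb/(b+1) \leq b$ and $rb/(b+1)<r$. We may thus fix non-integers $\kappa,\beta,\beta'$ such that
\[
0 < \kappa < \min(\alpha,1), \qquad \alpha < \beta < \frac{rb}{b+1}, \qquad \max(1,\beta) < \beta' < \min(b,\max(r,2)).
\]
The numbers $\beta_1 := \min(1,\beta)$ and $\beta_2 := \min(1,r-\beta)$ satisfy
\begin{equation}
\label{equation:threshold}
\kappa \leq \beta_1, \qquad b\beta_1 \geq \beta, \qquad b\beta_2 \geq \beta.
\end{equation}

\subsubsection{Extension to Euclidean space}

Embed $M$ smoothly in $\R^d$. Let $\pi : \mc{T} \to M$ be the nearest point projection from a tubular neighborhood, and let $\chi \in C^\infty_c(\mc{T})$ be equal to $1$ near $M$. Set $F := \chi \cdot (f \circ \pi) : \R^d \to \R^d$. We extend $u$ and $\varphi$ to $\R^d$ as $\chi\cdot(u \circ \pi)$ and $\chi\cdot(\varphi\circ\pi)$, keeping the same letters. The extensions have the same regularity as the original objects, and
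\begin{equation}
\label{equation:extended}
u \circ F - u = \varphi \qquad \text{in a neighborhood of } M.
\end{equation}

\subsubsection{Differences along curves}

Fix an even integer $m > \beta'$ and let $I := [-m/2,m/2]$. For a function $g$ on $I$, define
\[
\Delta g := \sum_{i=-m/2}^{m/2} (-1)^i \binom{m}{m/2+i} g(i).
\]
For a function $g$ on $\R^d$, we write $\Delta_h g(z)$ for $\Delta$ applied to $s \mapsto g(z+sh)$. The operator $\Delta_h$ annihilates polynomials of degree less than $m$, and its Fourier multiplier is $(2\sin(\xi\cdot h/2))^m$.

\begin{definition}
Let $0 < t \leq 1$. A map $\sigma$ from $I$ to a Euclidean space is a \emph{$t$-curve} with constant $C$ if
\[
|\sigma^{(j)}| \leq Ct^j \quad (0 \leq j \leq \lfloor\beta'\rfloor), \qquad [\sigma^{(\lfloor\beta'\rfloor)}]_{\beta'-\lfloor\beta'\rfloor} \leq Ct^{\beta'}.
\]
\end{definition}

In other words, $s \mapsto \sigma(s/t)$ is bounded in $C^{\beta'}(tI)$. The image of a $t$-curve under a $C^{\beta'}$ map is a $t$-curve, and Taylor's formula on $tI$ gives
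\begin{equation}
\label{equation:difference}
|\Delta(g \circ \sigma)| \leq C\|g\|_{C^a}\, t^a, \qquad 0 < a \leq \beta',
\end{equation}
where the norm is taken on a ball containing $\sigma(I)$.

\subsection{Choice of scales}
\label{ssection:scales}

\begin{lemma}
\label{lemma:scales}
There are integers $J_n \to \infty$ such that, setting
\[
\delta_n := 2^{-J_n}, \qquad \omega_n := \|u_{J_n}\|_\infty, \qquad B_n := \omega_n\delta_n^{-\beta},
\]
one has $\inf_n B_n > 0$, and $u = u_n^\flat + u_n^\sharp$ with
\begin{equation}
\label{equation:splitting}
\|u_n^\flat\|_{C^\beta} \leq CB_n, \qquad \|u_n^\sharp\|_\infty \leq C\omega_n, \qquad [u_n^\sharp]_\kappa \leq C\omega_n\delta_n^{-\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\eta>0$ with $\kappa < \alpha-\eta$ and $\alpha+\eta<\beta$. Let $G(j) := \log_2\|u_j\|_\infty + \alpha j$, so that $\limsup G(j)/j = 0$. Pick integers $T_n \to \infty$ with $G(T_n) \geq -\eta T_n/2$, and let $J_n$ maximize $j \mapsto G(j) - \eta|j-T_n|$. The maximum is at least $-\eta T_n/2$, which forces $J_n \to \infty$. Maximality also gives $G(j) \leq G(J_n) + \eta|j-J_n|$ for all $j$. Hence
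\[
2^{j\beta}\|u_j\|_\infty \leq B_n \quad (j \leq J_n), \qquad \|u_j\|_\infty \leq \omega_n 2^{-(\alpha-\eta)(j-J_n)} \quad (j > J_n).
\]
Applied to a fixed $j$ with $u_j \neq 0$, the first inequality bounds $B_n$ from below. The estimates \eqref{equation:splitting} hold with $u_n^\flat := \sum_{j \leq J_n} u_j$.
\end{proof}

For $x \in \R^d$, let $P_{n,x}$ be the Taylor polynomial of degree $\lfloor\beta\rfloor$ of $u_n^\flat$ at $x$. Its coefficients are $\mc{O}(B_n)$. By \eqref{equation:splitting}, the remainder $R_{n,x} := u - P_{n,x}$ satisfies, for all $y,y'$ within distance $t$ of $x$,
\begin{align}
\label{equation:growth}
|R_{n,x}(y)| &\leq C\omega_n\left(1 + (t/\delta_n)^\beta\right), \\
\label{equation:modulus}
|R_{n,x}(y) - R_{n,x}(y')| &\leq C\omega_n\left( \Big(\frac{t}{\delta_n}\Big)^{\beta-\beta_1}\Big(\frac{|y-y'|}{\delta_n}\Big)^{\beta_1} + \Big(\frac{|y-y'|}{\delta_n}\Big)^{\kappa}\right).
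\end{align}

\subsection{Definition and main properties}
\label{ssection:properties}

We need to take limits along all sequences of base points simultaneously. For this purpose we fix a nonprincipal ultrafilter on $\mathbb{N}$, and all limits in $n$ are taken along it. Bold letters denote bounded sequences $\bx = (x_n)$ in $\R^d$, which only need to be defined on a set belonging to the ultrafilter. We write $x$ for the limit of $\bx$, and set $f\bx := (f(x_n))$, $\pi\bx := (\pi(x_n))$ and $\bx+\delta z := (x_n + \delta_n z)$.

\begin{definition}
The \emph{blow-up} of $u$ along $\bx$ is the function
\[
U_\bx(z) := \lim_n \omega_n^{-1} R_{n,x_n}(x_n+\delta_n z), \qquad z \in \R^d.
\]
We also set $V_\bx(h) := \Delta_h U_\bx(0) = \lim_n \omega_n^{-1}\Delta_{\delta_n h}u(x_n)$.
\end{definition}

By \eqref{equation:growth} and \eqref{equation:modulus}, the convergence is locally uniform and $|U_\bx(z)| \leq C(1+|z|^\beta)$. The functions $V_\bx$ vanish at $0$, and on each ball they are bounded and equicontinuous, uniformly in $\bx$. By definition,
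\begin{equation}
\label{equation:shift}
\Delta_h U_\bx(z) = V_{\bx+\delta z}(h).
\end{equation}

\begin{lemma}[Chain rule]
\label{lemma:chain}
Let $(g_n,\sigma_n) : I \to \R\times\R^d$ be $\delta_n$-curves with a common constant. Assume that $g_n(0) \to g$ and $\sigma_n(s) = x_n + \delta_n s h + o(\delta_n)$. Then
\[
\lim_n \omega_n^{-1}\Delta\big(g_n\cdot (u \circ \sigma_n)\big) = g\,V_\bx(h).
\]
Consequently:
\begin{enumerate}
\item if $\bx$ is a sequence in $M$, then $V_\bx = V_{f\bx}\circ DF_x$;
\item if $x \in \mc{T}$, then $V_\bx = \chi(x)\, V_{\pi\bx}\circ D\pi_x$, and if $x \in M$, then $V_\bx = V_{\pi\bx}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u = P_{n,x_n} + R_{n,x_n}$. By \eqref{equation:difference}, the polynomial contributes $\mc{O}(B_n\delta_n^{\beta'}) = o(\omega_n)$ to the difference. On the other hand, $\omega_n^{-1}g_n(s)R_{n,x_n}(\sigma_n(s)) \to g\,U_\bx(sh)$ for each $s$. This proves the formula.

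For (1), take $g_n=1$ and $\sigma_n(s) = F(x_n+\delta_n sh)$, and use \eqref{equation:extended} together with $\Delta_{\delta_n h}\varphi(x_n) = o(\delta_n^\beta) = o(\omega_n)$. For the first part of (2), take $(g_n,\sigma_n)(s) = (\chi,\pi)(x_n+\delta_n sh)$. Applying it to $\pi\bx$ in place of $\bx$ gives $V_{\pi\bx} = V_{\pi\bx}\circ D\pi_x$ when $x \in M$, and the second part follows.
\end{proof}

\begin{lemma}
\label{lemma:nontrivial}
There is a sequence $\bx$ in $M$ such that $V_\bx \not\equiv 0$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{lemma:chain}(2), and since $u$ has compact support in $\mc{T}$, we get $V_\bx \equiv 0$ for every bounded sequence in $\R^d$. Then \eqref{equation:shift} gives $\partial_h^m U_\bx = 0$ for all $h$ in the sense of distributions, so every $U_\bx$ is a polynomial.

Now choose $x_n$ with $|u_{J_n}(x_n)| \geq \omega_n/2$. This sequence is bounded, because $u_{J_n} = o(\delta_n^\beta)$ uniformly at distance at least $1$ from $\supp u$. As the moments of $\psi$ vanish,
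\[
u_{J_n}(x_n) = \int R_{n,x_n}(x_n+\delta_n z)\psi(z)\,\dd z.
\]
Locally uniform convergence and \eqref{equation:growth} yield $|\int U_\bx\psi| \geq 1/2$. This is impossible for a polynomial.
\end{proof}

We say that $\bx$ \emph{lies over} $x \in M$ if it is a sequence in $M$ with limit $x$. Define
\[
N_x(h) := \sup\{|V_\bx(th)| ~:~ |t| \leq 1,\ \bx \text{ lies over } x\}, \qquad Z_x := \{h \in \R^d ~:~ N_x(h) = 0\}.
\]
The function $N_x$ is continuous, and nondecreasing along rays from the origin.

\begin{lemma}
\label{lemma:kernel}
The set $Z_x$ is a linear subspace containing $E^s_x$, $E^u_x$ and $(T_xM)^\perp$. For every $\bx$ lying over $x$, the function $V_\bx$ is invariant under translation by $Z_x$.
\end{lemma}

\begin{proof}
Let $h \in Z_x\setminus\{0\}$ and $U := U_\bx$. By \eqref{equation:shift} and Lemma \ref{lemma:chain}(2), $\Delta_{th}U \equiv 0$ for $|t| \leq 1$. Hence $U$ is a polynomial on each line parallel to $h$. For any $h' \in \R^d$, the function $\Delta_{h'}U$ is bounded by \eqref{equation:shift}, so it is constant on these lines. Thus $\Delta_{h'}\partial_h U = 0$ for all $h'$, and the distribution $\partial_h U$ is a polynomial.

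Let $\Pi$ be the orthogonal projection onto $h^\perp$. Integrating in the direction $h$, we see that $U - U \circ \Pi$ is a polynomial. Its degree is at most $\beta<m$ by the growth bound on $U$. Therefore $V_\bx = V_\bx\circ\Pi$.

This shows that $Z_x$ consists exactly of the vectors $h$ such that all the $V_\bx$ with $\bx$ over $x$ are invariant under $\R h$. These vectors form a subspace. Finally, $N_x = N_{f(x)}\circ DF_x$ by Lemma \ref{lemma:chain}(1), and $N_y(h) \to 0$ as $h \to 0$, uniformly in $y \in M$. Iterating forward or backward, we find that $N_x$ vanishes on $(T_xM)^\perp$, $E^s_x$ and $E^u_x$.
\end{proof}

We put $Y_x := Z_x^\perp$ and identify this space with $\R^d/Z_x$. The projection $E^c_x \to Y_x$ is onto. If $Y_x \neq 0$, then $N_x$ has a positive minimum on the unit sphere of $Y_x$. Hence, in all cases, there is $\eta_x>0$ such that
\begin{equation}
\label{equation:body}
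Q_x := \{h \in Y_x ~:~ N_x(h) \leq \eta_x\} \text{ is a compact neighborhood of } 0 \text{ in } Y_x.
\end{equation}

\section{Dynamical preliminaries}
\label{section:preliminaries}

We record the growth rates in \S\ref{ssection:rates}, construct in \S\ref{ssection:curves} the curves on which $u$ will be tested, and recall in \S\ref{ssection:paths} that accessibility is uniform.

\subsection{Rates}
\label{ssection:rates}

Let $c := 1/\min(\gamma,\hat\gamma)$, and note that $c > 1$ because $\gamma\hat\gamma<1$. By \eqref{equation:dominated} and compactness, there is $\theta \in (0,1)$ such that for all $x \in M$,
\begin{equation}
\label{equation:rates}
\begin{split}
\max\big(1,\|Df|_{E^c_x}\|\big) &< \theta\, c(x), \\
\max\big(\|Df|_{E^s_x}\|,\|(Df|_{E^u_x})^{-1}\|\big) &< \theta\, c(x)^{-b}.
\end{split}
\end{equation}
When a point $x$ is given, we write $c_k := \prod_{j=0}^{k-1}c(f^jx)$. Let $W^s_\eps(x)$ be the closed ball of radius $\eps$ in the stable leaf of $x$. By uniform continuity and induction on $k$, we can fix $\eps>0$ such that
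\begin{equation}
\label{equation:contraction}
|f^kx' - f^kx| \leq C\theta^k c_k^{-b}, \qquad x' \in W^s_{2\eps}(x), \quad k \geq 0.
\end{equation}
The diffeomorphism $f^{-1}$ is also $b$-dominated, and we take $\eps$ small enough to work for it too.

\subsection{Center curves}
\label{ssection:curves}

The next lemma is a finite-time version of the plaque family theorem of \cite{HPS}. We include the proof, since we need H\"older bounds on all the iterates.

\begin{lemma}
\label{lemma:curves}
Let $\varrho>0$. There is $C>0$ such that the following holds for every small enough $t_*>0$. Let $x \in M$, let $v \in E^c_x$ with $|v| \leq \varrho$, and let $0<\delta \leq t_*$. Put $t_k := \delta c_k$ and $k_* := \max\{k ~:~ t_k \leq t_*\}$. Then there are $t_k$-curves $\sigma_k : I \to \R^d$ with constant $C$, for $0 \leq k \leq k_*$, such that
\[
\sigma_k(0) = f^kx, \qquad \sigma_{k+1} = F\circ\sigma_k, \qquad \sigma_0(s) = x+\delta s v + o(\delta),
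\]
where the last estimate is uniform in $x,v,s$ as $\delta \to 0$.
\end{lemma}

\begin{proof}
Let $S_k := DF_{f^kx}$ and $G_k(z) := F(f^kx+z) - f^{k+1}x - S_kz$, so that $|DG_k(z)| \leq C|z|$. We look for $\sigma_k = f^kx+z_k$ with $z_{k+1} = S_kz_k+G_k(z_k)$.

Over $M$ we have a splitting $\R^d = H \oplus E^u$, where $H := E^s \oplus E^c\oplus (TM)^\perp$, and $DF$ maps each of these two bundles to itself. Given vectors $g_j = g_j^H + g_j^u$, decomposed at $f^{j+1}x$, set
\[
(\mc{G}g)_k := \sum_{j=0}^{k-1} S_{k-1}\cdots S_{j+1}\, g_j^H - \sum_{j=k}^{k_*-1} \big(S_j\cdots S_k|_{E^u}\big)^{-1}g_j^u.
\]
Then $(\mc{G}g)_{k+1} = S_k(\mc{G}g)_k+g_k$, and \eqref{equation:rates} gives
\begin{equation}
\label{equation:green}
|(\mc{G}g)_k| \leq C\sum_{j<k}\theta^{k-j}\frac{t_k}{t_j}|g_j| + C\sum_{j \geq k}\theta^{j-k}\Big(\frac{t_k}{t_j}\Big)^b|g_j|.
\end{equation}
Since $t_k$ increases with $k$, the operator $\mc{G}$ is bounded for each of the norms $\|g\|_a := \max_k t_k^{-a}|g_k|$, $1 \leq a \leq b$, uniformly in $x$ and $\delta$.

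Let $z^0_k(s) := \delta s\, Df^k_xv$, so that $\|z^0(s)\|_1 \leq C_0$ with $C_0$ depending on $\varrho$. On the ball $\|z\|_1 \leq 2C_0$, the linear operator $\mc{G}\circ DG(z)$ has norm $\mc{O}(t_*)$ for every $\|\cdot\|_a$. For small $t_*$ this norm is at most $1/2$, and the equation
\begin{equation}
\label{equation:fixed}
z = z^0(s) + \mc{G}(G(z))
\end{equation}
has a unique solution $z(s)$ in the ball. It vanishes at $s=0$, and it is as regular in $s$ as $F$ is, by the implicit function theorem. Differentiating once gives $\|z'\|_1 \leq C$.

Let $l := \lfloor\beta'\rfloor$. For $2 \leq j \leq l$, we have $z^{(j)} = \mc{G}(DG(z)z^{(j)} + g)$, where $g$ is a sum of terms $D^iG(z)(z^{(j_1)},\dots,z^{(j_i)})$ with $i \geq 2$ and $j_1+\dots+j_i = j$. By induction $\|g\|_j \leq C$, and so $\|z^{(j)}\|_j \leq C$.

Next, subtract the equations for $z^{(l)}$ at two parameters $s,s'$. For $i \leq l$, the $(\beta'-l)$-H\"older seminorm of $D^iG_k(z_k)$ is $\mc{O}(t_k^{\beta'-l})$. For $1 \leq i<l$, that of $z_k^{(i)}$ is $\mc{O}(t_k^{i+1})$. Hence the increment $y := z^{(l)}(s) - z^{(l)}(s')$ satisfies $y = \mc{G}(DG(z(s))y+g)$ with $\|g\|_{\beta'} \leq C|s-s'|^{\beta'-l}$. As $\beta' \leq b$, the same bound holds for $y$. So $\sigma_k$ is a $t_k$-curve with a uniform constant.

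Finally, \eqref{equation:green} and \eqref{equation:fixed} give
\[
|z_0(s) - \delta sv| \leq C\delta\sum_{j<k_*}\theta^jt_j \leq C\delta\sum_{j \geq 0}\theta^j\min\big(t_*,\delta\|c\|_\infty^j\big) = o(\delta). \qedhere
\]
\end{proof}

\subsection{Uniform accessibility}
\label{ssection:paths}

The following fact is well known.

\begin{lemma}
\label{lemma:paths}
There is an integer $\ell$ such that any two points of $M$ are joined by an $su$-path with $\ell$ legs, each of length at most $\eps$ (trivial legs are allowed).
\end{lemma}

\begin{proof}
Fix $o \in M$. The points that can be reached from $o$ with $j$ such legs form a compact set, and these sets cover $M$. By Baire's theorem, one of them contains a nonempty open set $O$. Any $y \in M$ is joined to $O$ by a path with legs of length less than $\eps$. By continuity of the foliations, the same holds for all points near $y$, with the same number of legs. Compactness of $M$ concludes the proof.
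\end{proof}

\section{Proof of the regularity theorem}
\label{section:regularity}

We first transport the blow-ups along a single leaf, and then use accessibility.

\subsection{Transport along the leaves}

We compare $u$ on a center curve with $u$ on a Euclidean translate of that curve. The translates do not form an orbit of $F$, and the point of the next estimate is that the resulting errors are summable.

\begin{proposition}
\label{proposition:estimate}
Let $\varrho>0$ and let $t_*$ be small enough. There is $C>0$ such that the following holds for all large $n$. Let $\sigma_k$ be the curves of Lemma \ref{lemma:curves} associated with $x$, $v$ and $\delta=\delta_n$. Let $x' \in W^s_{2\eps}(x)$, and set
\[
w_k := f^kx'-f^kx, \qquad \tau_k := \sigma_k+w_k, \qquad e_k := \Delta(u\circ\tau_k - u\circ\sigma_k).
\]
Then $|e_k| \leq C\omega_n\theta^{\kappa'k}$ for all $0 \leq k \leq k_*$, where $\kappa' := \min(\kappa,\beta_2)$.
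\end{proposition}

\begin{proof}
We drop the index $n$. The curves $\sigma_k$ and $\tau_k$ stay within $Ct_*$ of $M$, so \eqref{equation:extended} holds along them. For $k<k_*$, it gives
\begin{equation}
\label{equation:step}
e_k - e_{k+1} = \Delta(u\circ F\circ\tau_k - u\circ\tau_{k+1}) - \Delta(\varphi\circ\tau_k-\varphi\circ\sigma_k).
\end{equation}
By \eqref{equation:contraction} and \eqref{equation:threshold},
\begin{equation}
\label{equation:gain}
|w_k|^{\beta_2}t_k^\beta \leq C\theta^{\beta_2k}c_k^{\beta-b\beta_2}\delta^\beta \leq C\theta^{\beta_2k}\delta^\beta.
\end{equation}
Apply \eqref{equation:difference} with $a=\beta$ to the function $\varphi(\cdot+w_k)-\varphi$. Using \eqref{equation:translation}, \eqref{equation:gain} and $\delta^\beta \leq C\omega$, we find that the last term of \eqref{equation:step} is $\mc{O}(\omega\theta^{\beta_2k})$.

In the other term, write $u = P+R$, where $P$ and $R$ are the Taylor polynomial and the remainder from \S\ref{ssection:scales} at the point $f^{k+1}x'$. We have $P\circ F\circ\tau_k - P\circ\tau_{k+1} = \Psi\circ\sigma_k$, with
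\[
\Psi := \big((P\circ F)(\cdot+w_k) - P\circ F\big) - \big(P(\cdot+w_{k+1})-P\big)\circ F.
\]
The coefficients of $P$ are $\mc{O}(B)$, the map $F$ is $C^{\beta+\beta_2}$, and $|w_{k+1}| \leq C|w_k|$. So $\|\Psi\|_{C^\beta} \leq CB|w_k|^{\beta_2}$ by \eqref{equation:translation}. By \eqref{equation:difference} and \eqref{equation:gain}, the contribution of $P$ is also $\mc{O}(\omega\theta^{\beta_2k})$.

We turn to $R$. Both $F\circ\tau_k$ and $\tau_{k+1}$ stay within $Ct_k$ of $f^{k+1}x'$. Their difference equals $\Phi(\sigma_k)-\Phi(f^kx)$, where $\Phi := F(\cdot+w_k)-F$. Since $F$ is $C^2$, the Lipschitz constant of $\Phi$ is $\mc{O}(|w_k|)$, and therefore
\[
|F\circ\tau_k-\tau_{k+1}| \leq C|w_k|t_k \leq C\theta^kc_k^{1-b}\delta.
\]
By \eqref{equation:modulus}, \eqref{equation:threshold} and $b \geq 1$, the contribution of $R$ is at most
\[
C\omega\left(\theta^{\beta_1k}c_k^{\beta-b\beta_1} + \theta^{\kappa k}c_k^{(1-b)\kappa}\right) \leq C\omega\theta^{\kappa k}.
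\]
Altogether, $|e_k-e_{k+1}| \leq C\omega\theta^{\kappa'k}$.

At the final time, $\delta c_{k_*} \geq t_*/\|c\|_\infty$, so $|w_{k_*}| \leq C\theta^{k_*}\delta^b$. By \eqref{equation:splitting} and \eqref{equation:threshold},
\[
|e_{k_*}| \leq CB|w_{k_*}|^{\beta_1} + C\omega\delta^{-\kappa}|w_{k_*}|^\kappa \leq C\omega\theta^{\kappa k_*}.
\]
Summing the increments from $k$ to $k_*$ proves the proposition.
\end{proof}

Without center bunching, the linear maps that usually define the holonomy of $E^c$ may diverge. The functions $N_x$ show that they nevertheless stay bounded modulo the subspaces $Z_x$, which is all we need.

\begin{proposition}
\label{proposition:transport}
Let $* \in \{s,u\}$ and $x' \in W^*_\eps(x)$. There is a linear isomorphism $L : Y_x \to Y_{x'}$ such that, on $Y_x$,
\[
N_{x'}\circ L = N_x, \qquad V_{\bx'}\circ L = V_\bx
\]
for all $\bx$ over $x$ and $\bx'$ over $x'$ satisfying $x_n' \in W^*_{2\eps}(x_n)$.
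\end{proposition}

\begin{proof}
The objects $V_\bx$, $N_x$ and $Y_x$ are defined in terms of $u$ alone, and $u\circ f^{-1}-u = -\varphi\circ f^{-1}$. Replacing $f$ by $f^{-1}$ if necessary, we may assume that $*=s$.

Let $v \in E^c_x$ with $|v| < \varrho$, and choose $v_n \in E^c_{x_n}$ converging to $v$. Apply Proposition \ref{proposition:estimate} to $x_n,x_n',v_n$. For fixed $k$ and large $n$, we have $k \leq k_*$, and $\sigma_k,\tau_k$ are $\delta_n$-curves with a constant independent of $n$. They are of the form
\[
f^kx_n+\delta_ns\,Df^k_xv+o(\delta_n), \qquad f^kx'_n+\delta_ns\,Df^k_xv+o(\delta_n).
\]
Lemma \ref{lemma:chain} then gives $|V_{f^k\bx'}(Df^k_xv) - V_{f^k\bx}(Df^k_xv)| \leq C\theta^{\kappa'k}$. Let $L_k : E^c_x \to Y_{x'}$ be the map $(Df^k_{x'})^{-1}\circ D\pi_{f^kx'}\circ Df^k_x$ followed by the projection onto $Y_{x'}$. By Lemmas \ref{lemma:chain} and \ref{lemma:kernel}, the last inequality becomes
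\begin{equation}
\label{equation:approx}
|V_{\bx'}(L_kv) - V_\bx(v)| \leq C\theta^{\kappa'k}, \qquad |v|<\varrho.
\end{equation}
Here $C$ depends on $\varrho$ but not on the sequences.

By continuity of the stable foliation, every $\bx$ over $x$ is part of a pair $(\bx,\bx')$ as in the statement, and so is every $\bx'$ over $x'$. Taking suprema in \eqref{equation:approx}, we obtain
\begin{equation}
\label{equation:approxN}
|N_{x'}(L_kv) - N_x(v)| \leq C\theta^{\kappa'k}, \qquad |v|<\varrho.
\end{equation}
For all large $k$, the map $L_k$ therefore sends a fixed small ball into the compact set $Q_{x'}$ of \eqref{equation:body}. So a subsequence of $(L_k)$ converges to a linear map $L : E^c_x \to Y_{x'}$. By \eqref{equation:approx} and \eqref{equation:approxN}, the two required identities hold on $E^c_x$.

The identity $N_{x'}\circ L = N_x$ shows that $\ker L = E^c_x\cap Z_x$. Hence $L$ induces an injective map $Y_x \to Y_{x'}$, which satisfies the same identities. Exchanging $x$ and $x'$ gives $\dim Y_x = \dim Y_{x'}$, so this map is an isomorphism.
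\end{proof}

\subsection{Conclusion}
\label{ssection:conclusion}

\begin{proof}[Proof of Theorem \ref{theorem:regularity}]
By Lemma \ref{lemma:nontrivial}, there is a sequence $\bx$ over some $x \in M$ with $V_\bx \not\equiv 0$. By Lemma \ref{lemma:kernel}, $V_\bx$ does not vanish identically on $Y_x$.

Let $z \in Y_x$. The sequence $\by := \pi(\bx+\delta z)$ also lies over $x$. Join $x_n$ to $y_n$ by a path as in Lemma \ref{lemma:paths}. On a set of indices belonging to the ultrafilter, the type of the $i$-th leg (stable or unstable) does not depend on $n$. The limits of consecutive vertices lie on a common leaf, at distance at most $\eps$. Applying Proposition \ref{proposition:transport} $\ell$ times, we get $L_z \in \mathrm{GL}(Y_x)$ such that
\[
N_x\circ L_z = N_x, \qquad V_\by\circ L_z = V_\bx \qquad \text{on } Y_x.
\]
In particular $L_z(Q_x) = Q_x$, and so $|\det L_z| = 1$. By \eqref{equation:shift} and Lemma \ref{lemma:chain}(2),
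\[
\int_{Q_x}\Delta_hU_\bx(z)\,\dd h = \int_{Q_x}V_\by(h)\,\dd h = \int_{Q_x}V_\bx(h)\,\dd h.
\]
The right-hand side is independent of $z$. The left-hand side is the convolution of the tempered function $U_\bx|_{Y_x}$ with a compactly supported measure whose Fourier transform is
\[
\xi \longmapsto \int_{Q_x}\big(2\sin(\xi\cdot h/2)\big)^m\,\dd h.
\]
Since $m$ is even and $Q_x$ has nonempty interior, this smooth function is positive for $\xi \neq 0$. It follows that the Fourier transform of $U_\bx|_{Y_x}$ is supported at the origin. Thus $U_\bx|_{Y_x}$ is a polynomial, of degree at most $\beta<m$, and $V_\bx$ vanishes on $Y_x$. This contradiction shows that $\alpha \geq rb/(b+1)$, which proves the theorem by the reduction made in \S\ref{ssection:setting}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:cases}]
Each iterate $f^k$ is accessible, and $u\circ f^k-u = \sum_{j=0}^{k-1}\varphi\circ f^j$ is $C^r$. In case (1), for every $b$ some iterate is $b$-dominated. Apply Theorem \ref{theorem:regularity} and let $b \to \infty$. In case (2), the norms of $Df^k|_{E^c_x}$ and of its inverse are comparable, uniformly in $k$ and $x$. Partial hyperbolicity then implies that $f^k$ is $1$-dominated for large $k$, and the theorem applies with $b=1$.
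\end{proof}

\section{Proof of the sharpness statements}
\label{section:examples}

The notation of \S\S\ref{section:blowups}--\ref{section:regularity} is no longer in force. We give a criterion for loss of regularity in \S\ref{ssection:criterion} and a tool for accessibility in \S\ref{ssection:skew}. The two examples are constructed in \S\ref{ssection:dissipative} and \S\ref{ssection:conservative}, and accessibility classes are treated in \S\ref{ssection:classes}.

\subsection{A criterion for loss of regularity}
\label{ssection:criterion}

\begin{lemma}
\label{lemma:criterion}
Let $f$ be a smooth diffeomorphism of a torus. Let $B$ be a small ball centered at a point $o$, and let $z$ be the last coordinate, with $z(o)=0$. Let $1<\mu<\lambda$. Suppose that for all $n \geq n_0$ there is a smooth function $0 \leq a_n \leq 1$ such that:
\begin{enumerate}
\item $\|a_n\circ f^{\pm n}\|_{C^j} \leq C_j\mu^{jn}$ for every integer $j \geq 0$;
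\item $a_n\circ f^k = 0$ on $B$ for $0<|k| \leq n$;
\item $a_n = 0$ on $B\cap\{z \leq 0\}$, and $a_n(o+\lambda^{-n}\partial_z) = 1$.
\end{enumerate}
Then for every $r>0$ there are $\varphi \in C^r$ and a continuous solution $u$ of \eqref{equation:cohomological} which is not $C^\alpha$ near $o$ for any $\alpha > r\log\mu/\log\lambda$. If moreover $\alpha \geq 1$, the graph of $u$ is not a $C^\alpha$ submanifold near $(o,0)$.
\end{lemma}

\begin{proof}
Set
\[
u := \sum_{n \geq n_0}\frac{\mu^{-rn}}{n^2}\sum_{k=-n}^{n-1}a_n\circ f^k, \qquad \varphi := \sum_{n \geq n_0}\frac{\mu^{-rn}}{n^2}\big(a_n\circ f^n - a_n\circ f^{-n}\big).
\]
The first series converges uniformly, and $u\circ f-u = \varphi$. By (1) and interpolation, $\|a_n\circ f^{\pm n}\|_{C^r} \leq C\mu^{rn}$, so the second series converges in $C^r$.

By (2) and (3), $u$ vanishes on $B\cap\{z \leq 0\}$, while $u(o+\lambda^{-n}\partial_z) \geq n^{-2}\mu^{-rn}$. If $u$ is $C^\alpha$ near $o$, its Taylor polynomial at $o$ is zero. Then $n^{-2}\mu^{-rn} = \mc{O}(\lambda^{-\alpha n})$, that is, $\alpha \leq r\log\mu/\log\lambda$.

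Finally, suppose that the graph is a $C^\alpha$ submanifold near $(o,0)$, with $\alpha \geq 1$. It contains a horizontal half-ball centered at that point, so its tangent space there is horizontal. Hence $u$ is $C^\alpha$ near $o$.
\end{proof}

We fix a smooth function $\psi : \R \to [0,1]$ supported in $[1/2,2]$ with $\psi(1)=1$.

\subsection{Skew products and quadrilaterals}
\label{ssection:skew}

Let $\Lambda>1$ be the expanding eigenvalue of $A$. Consider a smooth skew product $f(x,w) = (Ax,f_x(w))$ whose fiber is a torus, and assume that $\|Df_x^{\pm1}\|<\Lambda$ for some metric on the fiber. We recall some standard consequences of the cone criterion and the stable manifold theorem \cite{HPS}.

The map $f$ is partially hyperbolic, with $E^c$ tangent to the fibers. The bundles $E^s,E^u$ project isomorphically onto those of $A$, so one can take $\nu$ and $\hat\nu$ arbitrarily close to $\Lambda^{-1}$ while keeping the given metric on $E^c$. Write $f^n(x,w) = (A^nx,f^n_x(w))$. The strong stable leaf of $(x,w)$ consists of the points $(x',H_{x,x'}(w))$, with $x'$ on the stable line of $x$ and
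\[
H_{x,x'} := \lim_{n \to +\infty}(f^n_{x'})^{-1}\circ f^n_x.
\]
Unstable leaves are described by the same formula with $n \to -\infty$. These \emph{holonomies} are homeomorphisms of the fiber, and they depend continuously on the segment from $x$ to $x'$.

Decompose $(1,0) = v^u-v^s$ along the unstable and stable eigenlines of $A$. The vectors $v^u$ and $v^s$ project to the same point $p \in \T^2$, which is homoclinic to $0$. The map sending a vector of $\Z^2$ to its unstable component modulo $\Z^2$ is injective and commutes with $A$. It follows that the orbits of $\pm p$ and $\pm 2p$ are infinite and pairwise distinct, and they accumulate only at $0$. Choose a small disc $D$ around $2p$, disjoint from $-D$, whose closure contains neither $0$ nor any other point of these four orbits.

For $t \in [-1,1]$, let $H_t$ be the composition of the holonomies around the parallelogram with successive vertices $0$, $tv^u$, $t(v^u+v^s)$, $tv^s$. Then $t \mapsto H_t$ is continuous, $H_0 = \id$, and $(0,H_t(w))$ lies in the accessibility class of $(0,w)$.

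\begin{lemma}
\label{lemma:quadrilateral}
Suppose that $f_x = G\circ R_x$, where $G$ does not depend on $x$ and $R_x = \id$ for $x \notin D\cup(-D)$. Then $H_{\pm1} = R_{\pm2p}^{-1}$.
\end{lemma}

\begin{proof}
For $t=1$, the vertices project to $0,p,2p,p$. Along their orbits, the fiber map equals $G$ except at the point $2p$. The holonomy of an unstable side only involves fiber maps at negative times, so it is the identity. So is the holonomy of the stable side from $p$ to $0$. The stable side from $p$ to $2p$ contributes $(G^nR_{2p})^{-1}G^n = R_{2p}^{-1}$. The case $t=-1$ is the same.
\end{proof}

\begin{lemma}
\label{lemma:circle}
If a group of circle homeomorphisms contains a continuous path from the identity to an element without fixed points, then it acts transitively.
\end{lemma}

\begin{proof}
Every orbit contains a nontrivial arc. It therefore has an interior point, and so it is open. The circle is connected, so there is only one orbit.
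\end{proof}

\subsection{The optimal example}
\label{ssection:dissipative}

\begin{proof}[Proof of Theorem \ref{theorem:sharp}]
Choose $\Gamma \in (1,\Lambda^{1/b})$ and $\mu>\Lambda$, and set $\lambda := \Gamma\mu$. Taking $\Gamma$ close to $\Lambda^{1/b}$ and $\mu$ close to $\Lambda$, we may assume that $\log\mu/\log\lambda<q$.

\medskip
\noindent\emph{Step 1: the diffeomorphism.} We use coordinates $(x,y,z) \in \T^2\times\T\times\T$ and the following objects:
\begin{itemize}
\item the time-$\eps$ map $h$ of the vector field $\sin(2\pi y)\partial_y$, with $\eps>0$ small;
\item the flow $\Phi^t$ of a smooth vector field $X(z)\partial_z$ on $\T$, with $|X'| \leq 1$ and $X(z)=z$ near $0$;
\item a smooth function $T : \T \to [-\log\Gamma,\log\Gamma]$, equal to $-\log\Gamma$ on $[-1/6,1/6]$ and to $\log\Gamma$ on $[1/3,2/3]$;
\item a smooth function $\chi$ on $\T$, supported in $(2/3,5/6)$, with $\chi(3/4)=1$;
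\item a small smooth function $\rho$ on $\T^2$, supported in $D$, with $\rho_0 := \rho(2p)>0$.
\end{itemize}
Define $f(x,y,z) := (Ax,G(R_x(y,z)))$, where
\begin{align*}
R_x(y,z) &:= \big(y+\rho(x)+\rho(-x),\ z+\rho(x)\chi(y)\big), \\
G(y,z) &:= \big(h(y),\ \Phi^{T(y)}(z)\big).
\end{align*}
This diffeomorphism projects onto $g(x,y) := (Ax,h(y+\rho(x)+\rho(-x)))$.

The derivative of $f$ along the $(y,z)$-fibers is triangular. One diagonal entry is $1+\mc{O}(\eps)$, and the other is a continuous function $J$ with values in $[\Gamma^{-1},\Gamma]$. In the metric $\dd y^2+\eta^2\dd z^2$, the off-diagonal entry is $\mc{O}(\eta)$. For small $\eps$ and $\eta$, the setting of \S\ref{ssection:skew} applies, and we can take $\gamma$ and $\hat\gamma$ as close as we wish to $\min(1,J)$ and $\min(1,J^{-1})$. For these limiting values, each of $\gamma^b$, $\hat\gamma^b$, $\gamma\hat\gamma^b$ and $\hat\gamma\gamma^b$ is at least $\Gamma^{-b}>\Lambda^{-1}$. Hence $f$ is strongly $b$-bunched.

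\medskip
\noindent\emph{Step 2: accessibility.} The homeomorphism $H_t$ projects onto a homeomorphism $\bar H_t$ of the $y$-circle, which is the corresponding holonomy of $g$. By Lemma \ref{lemma:quadrilateral}, $\bar H_1$ is the rotation by $-\rho_0$. So the group generated by the $H_t$ permutes the circles $\{y=\mathrm{const}\}$ transitively, by Lemma \ref{lemma:circle}.

Since $g$ commutes with $(x,y) \mapsto (-x,y)$, we have $\bar H_{-t} = \bar H_t$. Thus $H_{-t}^{-1}H_t$ preserves each of these circles. By Lemma \ref{lemma:quadrilateral},
\[
H_{-1}^{-1}H_1(y,z) = \big(y,\ z-\rho_0\chi(y-\rho_0)\big),
\]
which has no fixed point on the circle $\{y = 3/4+\rho_0\}$. By Lemma \ref{lemma:circle}, this circle lies in a single orbit of the group. The whole fiber over $x=0$ is therefore contained in one accessibility class. Every point can be joined to this fiber by lifting an $su$-path of $A$, so $f$ is accessible.

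\medskip
\noindent\emph{Step 3: a wandering set.} Let $K_- := \T^2\times[-1/8,1/8]$ and $K_+ := \T^2\times[3/8,5/8]$. Take $\rho$ small compared with $\eps$. Then $g(K_+) \subset K_+$ and $g^{-1}(K_-) \subset K_-$. On $\T^2\times[1/8,3/8]$, the map $g$ increases $y$ and $g^{-1}$ decreases it, by amounts that are bounded away from $0$ and less than $1/8$.

Let $O$ be the product of $\T^2$ with a small open interval around $1/4$. Then $g^k(O)\cap O = \emptyset$ for $k \neq 0$, and $g^{\pm k}(O) \subset K_\pm$ for all large $k$. The whole orbit of $O$ lies in $\T^2\times[-1/8,5/8]$, where $\chi$ vanishes. Over this orbit, and as long as $|z|$ is small, $f$ acts on $z$ by multiplication by a factor in $[\Gamma^{-1},\Gamma]$. Over $K_\pm$, this factor equals $\Gamma^{\pm1}$. Hence there are smooth positive functions $S_\pm$ on $O$, independent of $n$, such that for all large $n$,
\begin{equation}
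\label{equation:linear}
f^{\pm n}(w,z) = \big(g^{\pm n}(w),\ \Gamma^nS_\pm(w)z\big), \qquad w \in O, \quad |z| \leq 2\lambda^{-n}.
\end{equation}
Indeed, $|z|$ stays below $2\mu^{-n}$ along these orbit segments.

\medskip
\noindent\emph{Step 4: the functions $a_n$.} Let $o := (w_0,0)$ with $w_0 \in O$. Choose $\zeta \in C_c^\infty(O)$ with values in $[0,1]$ and $\zeta(w_0)=1$. For large $n$, set
\[
a_n(w,z) := \zeta(w)\psi(\lambda^nz), \qquad |z| \leq 1/2.
\]
Conditions (2) and (3) of Lemma \ref{lemma:criterion} hold for any small ball $B \subset O\times\T$ centered at $o$. By \eqref{equation:linear},
\[
a_n\circ f^{\mp n}(w,z) = \Psi_\pm\big(g^{\mp n}(w),\ \mu^nz\big), \qquad \Psi_\pm(w,t) := \zeta(w)\psi\big(t/S_\pm(w)\big).
\]
The functions $\Psi_\pm$ are smooth, compactly supported and independent of $n$. Since $\|Dg^{\pm n}\| \leq C\Lambda^n$ and $\mu>\Lambda$, the chain rule bounds the derivatives of order $j$ of $g^{\pm n}$ by $C_j\mu^{jn}$. This gives condition (1), and the theorem follows from Lemma \ref{lemma:criterion}.
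\end{proof}

\subsection{The conservative example}
\label{ssection:conservative}

There are no wandering open sets in the conservative case, so we localize near a single heteroclinic orbit.

\begin{proof}[Proof of Theorem \ref{theorem:conservative}]
Let $\rho$ be a $C^\infty$-small function supported in $D$ and equal to a constant $\rho_0>0$ near $2p$. By Lemmas \ref{lemma:quadrilateral} and \ref{lemma:circle}, the volume-preserving map
\[
f_0(x,z) := (Ax,\ z+\rho(x))
\]
is accessible. Accessibility is $C^1$-open among partially hyperbolic diffeomorphisms with one-dimensional center \cite{Didier}, so all small perturbations of $f_0$ are accessible.

The orbit of $o := (2p,0)$ tends to the fixed point $o_- := (0,0)$ in the past and to the fixed point $o_+ := (0,\rho_0)$ in the future. Along this orbit, $Df_0 = A\times\id$. Near each of $o_\pm$, take affine coordinates $(x_u,x_s,z)$ centered at that point, with axes along the eigendirections. In a small ball around $o_-$, the orbit lies on the $x_u$-axis. In a small ball around $o_+$, it lies on the $x_s$-axis. We take these balls disjoint, and choose bump functions $\chi_\pm$ supported in them and equal to $1$ near $o_\pm$. Let $X$ be the divergence-free vector field given by
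\begin{align*}
X &= \partial_z(x_sz\chi_-)\,\partial_{x_s} - \partial_{x_s}(x_sz\chi_-)\,\partial_z &&\text{near } o_-, \\
X &= -\partial_z(x_uz\chi_+)\,\partial_{x_u} + \partial_{x_u}(x_uz\chi_+)\,\partial_z &&\text{near } o_+,
\end{align*}
and by $0$ elsewhere. At each point of the orbit of $o$, the field $X$ vanishes and $DX$ is diagonal, with last entry $\chi_+-\chi_-$.

Let $f := \exp(\eps X)\circ f_0$ with $\eps>0$ small. This map preserves volume, is accessible, and is as close to $A\times\id$ as we wish. The orbit of $o$ is unchanged. The derivative $Df^k_o$ is diagonal, and its last entry is comparable to $e^{\eps|k|}$ for all $k \in \Z$. Therefore
\begin{equation}
\label{equation:covector}
\big|\dd(z\circ f^{\pm n})(f^{\mp n}o)\big| \leq Ce^{-\eps n}, \qquad n \geq 0.
\end{equation}

Choose $L \geq e^\eps$ such that the derivatives of order $j \geq 1$ of $f^{\pm n}$ are bounded by $C_jL^{jn}$. Let $\zeta : \R^3 \to [0,1]$ be smooth, supported in the unit ball and equal to $1$ near $0$. Set
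\[
\mu := L^5, \qquad \lambda := e^\eps\mu, \qquad a_n(w) := \zeta\big(L^{4n}(w-o)\big)\,\psi\big(\lambda^nz(w)\big).
\]
Condition (3) of Lemma \ref{lemma:criterion} holds for large $n$. For $|k| \leq n$, the function $a_n\circ f^k$ is supported within distance $CL^{-3n}$ of $f^{-k}o$. Since $o$ is not periodic and is isolated in the closure of its orbit, condition (2) holds for a small ball $B$ and large $n$.

It remains to check (1). On the support of $a_n\circ f^{\pm n}$, the estimate \eqref{equation:covector} and the bound on second derivatives give
\[
\lambda^n|\dd(z\circ f^{\pm n})| \leq C\lambda^n\big(e^{-\eps n}+L^{2n}L^{-3n}\big) \leq C\mu^n.
\]
For $j \geq 2$, the derivatives of order $j$ of $\lambda^nz\circ f^{\pm n}$ are at most $C_jL^{(6+j)n} \leq C_j\mu^{jn}$. For $j \geq 1$, those of $L^{4n}(f^{\pm n}-o)$ are at most $C_jL^{(4+j)n} \leq C_j\mu^{jn}$. Condition (1) follows by the chain rule. Lemma \ref{lemma:criterion} now proves the theorem for any $q$ with $\log\mu/\log\lambda<q<1$.
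\end{proof}

\subsection{Accessibility classes}
\label{ssection:classes}

\begin{proof}[Proof of Corollary \ref{corollary:classes}]
Since $k<r+1$, we can choose $q$ with $r/(r+1)<q<r/k$. Let $f$ be the diffeomorphism of $M=\T^4$ constructed in \S\ref{ssection:dissipative} for $b=r$ and this $q$. Lemma \ref{lemma:criterion} provides $\varphi \in C^k(M)$ and a continuous solution $u$ whose graph is not a $C^r$ submanifold near $(o,0)$. Consider the $C^k$ diffeomorphism
\[
\hat f : M\times\T \to M\times\T, \qquad \hat f(w,t) := (f(w),\ t+\varphi(w)).
\]
As $f$ is strongly $r$-bunched, $\hat f$ is partially hyperbolic and $r$-bunched. Its strong leaves project onto those of $f$, and two points over the same stable (respectively unstable) leaf of $f$ lie on the same strong leaf of $\hat f$ exactly when they are forward (respectively backward) asymptotic. These facts are in \cite[\S 2 and Proposition 3.1]{Wilkinson}.

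The graph $\Sigma$ of $u$ modulo $1$ is compact and $\hat f$-invariant. Since $u$ is uniformly continuous, $\Sigma$ is saturated by both strong foliations. Since $f$ is accessible, it is a single accessibility class.

Suppose that $\Sigma$ is the image of an injective $C^r$ immersion of a manifold $N$. Composing with the projection onto $M$ gives a $C^1$ bijection $N \to M$. Then $\dim N \geq \dim M$, as the image has positive measure. By invariance of domain, the dimensions are equal and the bijection is a homeomorphism. The immersion is thus an embedding, and $\Sigma$ is a $C^r$ submanifold, which contradicts the choice of $u$.

When $k=r$, the same argument applies to a diffeomorphism of $\T^3$ from \S\ref{ssection:conservative}, chosen close enough to $A\times\id$ to be strongly $r$-bunched. In that case $\hat f$ preserves the volume of $\T^4$.
\end{proof}

\end{document}
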